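\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\te}{\theta}
\newcommand{\p}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\br}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Oscillations of a rotating fluid in a torus]
{Almost periodicity and its failure for oscillations of a rotating fluid in a torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is proved that, for almost every aspect ratio, a solid torus of circular or elliptic section has a complete system of inertial modes, so that all small oscillations of an ideal fluid rotating in it are almost periodic. Thus, ellipsoids are not the only smooth containers with this property. For a residual set of aspect ratios the modes are shown to be incomplete: the nonsteady axisymmetric oscillations have purely singular continuous spectrum.
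\end{abstract}

\maketitle

\section*{Introduction}

We consider small oscillations of an ideal incompressible fluid which fills a bounded container $\Omega\subset\R^3$ and rotates with it about the axis $Oz$:
\begin{equation}\label{1}
u_t+e_z\times u+\nabla p=0,\quad \operatorname{div}u=0,\quad
u\cdot n|_{\p\Omega}=0,\quad u|_{t=0}=u_0.
\end{equation}
Let $H$ be the orthogonal complement of the gradients in $L_2(\Omega;\C^3)$, let $\Pi$ be the orthogonal projection onto $H$, and put $Ju=i\,e_z\times u$. The \emph{Poincar\'e operator} $P=\Pi J$ is bounded and selfadjoint on $H$, and the solution of (\ref{1}) is $u(t)=e^{itP}u_0$. Together with (\ref{1}) we treat the first boundary problem for the Sobolev equation,
\begin{equation}\label{2}
\Delta p_{tt}+p_{zz}=0,\qquad p|_{\p\Omega}=0.
\end{equation}
It has the form $p''=-Ap$, where $A=\Delta^{-1}\p_z^2$ is a bounded selfadjoint operator on the space $H^1_0(\Omega)$ with the norm $\|\nabla p\|_{L_2}$.

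These problems go back to Poincar\'e \cite{Poi} and Sobolev \cite{Sob}. The spectrum of $P$ is $[-1,1]$ and that of $A$ is $[0,1]$ (see \cite{Ale,Ral}), but the type of the spectrum depends on $\Omega$. The central question is for which containers all solutions are almost periodic in time or, equivalently, the eigenfunctions (the \emph{inertial modes}) form a complete system.

Completeness holds in vertical cylinders with horizontal lids, where the variables separate. It also holds in ellipsoids, where the modes are polynomials; see Bryan \cite{Bry}, Backus and Rieutord \cite{BR}, Ivers \cite{Ive}, and Colin de Verdi\`ere and Vidal \cite{CV}. To our knowledge, no other container with smooth boundary was known to have this property.

Most other results go in the opposite direction. Aleksandryan \cite{Ale} showed that small deformations of a plane domain can create continuous spectrum, and Fokin \cite{Fok} found plane domains with a singular component of the spectrum. Troitskaya constructed containers with edges in which some solutions are not almost periodic \cite{Tro94}. In the paper \cite{Tro}, which is our starting point, she obtained absolutely continuous spectrum and rapidly decaying solutions in a triangle, where the characteristics are focused into a vertex. Focusing onto closed characteristics, or wave attractors, also gives absolutely continuous spectrum \cite{CS,DWZ,Li2}. On the other hand, forced waves in a plane domain stay bounded if the characteristics have a sufficiently irrational rotation number \cite{Li1}. These results suggest that the behavior of the characteristics decides the question.

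In the present paper the container is the solid torus
\begin{equation}\label{3}
\Omega_{R,b}=\{(r-R)^2+z^2/b^2<1\},\qquad R>1,\quad b>0,
\end{equation}
where $(r,\varphi,z)$ are cylindrical coordinates. For $b=1$ it is the ordinary round torus. In Section \ref{s1} we prove that, for every $b$ and almost every $R$, the operators $P$ and $A$ have pure point spectrum. The torus need not be thin. In Section \ref{s2} we show that ``almost every'' cannot be replaced by ``every'': for a residual set of $R$ (that is, a set containing a dense $G_\delta$), there is no axisymmetric mode of nonzero frequency, and the corresponding spectrum is purely singular continuous. The consequences for the behavior of solutions as $t\to\infty$ are given in Section \ref{s3}. The meridional section of (\ref{3}) and the characteristics in it do not depend on $R$. Nevertheless, every interval of values of $R$ contains both tori whose modes are complete and tori whose modes are not.

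The contrast between almost all and generic values of a parameter is familiar for rank one perturbations from the work of Simon and Wolff \cite{SW}, Gordon \cite{Gor}, and del Rio, Makarov and Simon \cite{DMS}. Their theorems do not apply here. In Section \ref{s1} we borrow two other ideas from localization theory: decoupling by long barriers \cite{SS}, and the removal of double resonances by estimates for subharmonic functions, as in \cite{BG}. In Section \ref{s2} we first obtain analyticity in the parameter and then study complex singularities. An analogous general plan is followed for integrable billiards in the preprint \cite{OAI}, whose results we do not use.

\section{Pure point spectrum of the operators $P$ and $A$ for almost every torus}\label{s1}

1. Put
$$
\ep=1/R,\qquad x=r-R,\qquad y=z/b,\qquad \rho=1+\ep x.
$$
The meridional section becomes the unit disc $D$. We parametrize $\p D$ by $x=\sin\te$, $y=\cos\te$. Both operators split into \emph{sectors} indexed by $m\in\Z$, in which the functions, or the cylindrical components of the fields, are proportional to $e^{im\varphi}$. We omit this factor.

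For $0<|\la|<1$ define $\al\in(0,\pi/2)$, $a$ and $\ell_\pm$ by
$$
a=\tan\al=\frac{\sqrt{1-\la^2}}{b|\la|},\qquad
\ell_\pm=y\cos\al\pm x\sin\al.
$$
Note that $\ell_\pm=\cos(\te\mp\al)$ on $\p D$. Introduce the operators
\begin{gather*}
Lv=v_{xx}-a^2v_{yy}-Vv,\qquad V(x)=\Bigl(m^2-\frac14\Bigr)\frac{\ep^2}{\rho^2},\\
Nv=\Bigl(xv_x-a^2yv_y+\Bigl(\frac m\la-\frac12\Bigr)\frac{\ep x}{\rho}\,v\Bigr)\Big|_{\p D}.
\end{gather*}
If $p=\rho^{-1/2}v$, then $Lv=\rho^{1/2}(\Delta p-\la^{-2}p_{zz})$. The field $U=(J-\la)^{-1}\nabla p$ has the components
$$
U_r=\frac{\la p_r+mp/r}{1-\la^2},\qquad
U_\varphi=i\,\frac{p_r+\la mp/r}{1-\la^2},\qquad U_z=-\frac{p_z}\la .
$$
For any field $U$ write $\Gamma U=(1-\la^2)\la^{-1}\rho^{1/2}(xU_r+yU_z/b)|_{\p D}$; this is a nonvanishing multiple of $U\cdot n$. For the field above,
\begin{equation}\label{4}
(1-\la^2)\la^{-1}\rho^{1/2}\operatorname{div}U=Lv,\qquad \Gamma U=Nv.
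\end{equation}

\begin{teo}\label{t1}
For every $b>0$ and Lebesgue almost every $R>1$, the operators $P$ and $A$ in the torus $\Omega_{R,b}$ have complete systems of eigenfunctions.
\end{teo}

The proof rests on four lemmas. The two operators are treated together: the \emph{boundary datum} of a function $v$ means $Nv$ in the case of $P$ and $v|_{\p D}$ in the case of $A$. The letters $C,c$ denote positive constants.

\begin{lem}\label{l1}
Suppose that the spectrum of $P$ (or $A$) in the sector $m$ is not pure point. Then there are a number $\la$ with $0<|\la|<1$ and $\al/\pi$ irrational, and a distribution $w\notin C^\infty$ on $\p D$, such that $w$ annihilates the boundary data of all solutions $v\in C^\infty(\overline D)$ of $Lv=0$. In the case of $P$ with $m=0$, we have in addition $w(1)=0$.
\end{lem}

\begin{proof}
We first show that, for any smooth $f=(f_0,f_1,f_2)$ on $\overline D$, the equation
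\begin{equation}\label{5}
Lv+\p_xf_1+\p_yf_2+f_0=0
\end{equation}
has a smooth solution such that, for every $w\in C^\infty(\p D)$,
\begin{equation}\label{6}
\Bigl|\int wv\,d\te\Bigr|+\Bigl|\int w\,(Nv+xf_1+yf_2)\,d\te\Bigr|\le C_w\|f\|_{L_2(D)}.
\end{equation}
Write $(f_1,f_2)=f_+\cdot(1,a)+f_-\cdot(1,-a)$. Solve $(\p_x\mp a\p_y)v_\pm=-f_\pm$ by integrating along the chords $\ell_\pm=\mathrm{const}$ from their midpoints. Then $\|v_\pm\|_{L_2(D)}\le C\|f\|_{L_2}$. Since $(1-\ell_\pm^2)^{-1/2}\in L_2(D)$, we also have
$$
\int|v_\pm|\,d\te\le C\iint_D|f_\pm|(1-\ell_\pm^2)^{-1/2}dx\,dy\le C\|f\|_{L_2}.
$$
Extend $V(v_++v_-)-f_0$ to a smooth compactly supported function in the strip $|x|\le1$, at most doubling its $L_2$-norm. Let $v_*$ be the solution of the hyperbolic Cauchy problem for $L$ with this right-hand side and zero data at $x=0$. The energy estimate gives $\|v_*\|_{H^1(D)}\le C\|f\|_{L_2}$. The function $v=v_++v_-+v_*$ solves (\ref{5}), and
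$$
Nv+xf_1+yf_2=a\,\p_\te(v_--v_+)+\Bigl(\frac m\la-\frac12\Bigr)\frac{\ep x}\rho(v_++v_-)+Nv_*.
$$
Integration by parts in $\te$, the trace inequality, and Green's formula for $v_*$ now give (\ref{6}).

Consider the operator $P$. We use the standard construction of generalized eigenfunctions \cite{Ber}, working within the sector $m$. Take a vector with a nonzero continuous spectral measure $\mu$. Let $\mathcal U:L_2(D;\C^3)\to L_2(\mu)$ be the projection onto its cyclic subspace followed by the spectral representation. The embedding $H^2(D)\subset L_2(D)$ is Hilbert--Schmidt. Hence there are bounded functionals $\psi_\la$ on $H^2$ such that $(\mathcal UF)(\la)=\psi_\la(F)$ for $\mu$-almost all $\la$. The map $\mathcal U$ is onto and $H^2$ is dense and separable. Therefore, for $\mu$-almost all $\la$, we have $\psi_\la\ne0$ and
\begin{equation}\label{7}
\psi_\la(\nabla p)=0,\qquad \psi_\la((J-\la)U)=0
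\end{equation}
for all smooth $p$ and all smooth $U\in H$. Since $\mu$ is continuous, we can choose such a $\la\ne0,\pm1$ which is not an eigenvalue and for which $\al/\pi$ is irrational.

For $g\in C^\infty(\p D)$ choose a smooth solenoidal field $U$ with $\Gamma U=g$, for instance the gradient of a solution of the Neumann problem. Put $w(g)=\psi_\la((J-\la)U)$. By (\ref{7}) this does not depend on the choice of $U$. If $m=0$, this defines $w$ only on the hyperplane $\int\rho^{1/2}g\,d\te=0$, and we extend it by $w(1)=0$. By elliptic regularity $w$ is a distribution. By (\ref{4}) and (\ref{7}), $w(Nv)=0$ whenever $Lv=0$.

Let $F$ be any smooth field. The condition that $U=(J-\la)^{-1}(F+\nabla(\rho^{-1/2}v))$ be solenoidal is an equation (\ref{5}) with $|f|\le C|F|$, and $\Gamma U=Nv+xf_1+yf_2$. Thus $\psi_\la(F)=w(Nv+xf_1+yf_2)$. If $w$ were smooth, $\psi_\la$ would be bounded on $L_2$ by (\ref{6}). By (\ref{7}) it would then be represented by an eigenvector of $P$ with eigenvalue $\la$, contrary to the choice of $\la$.

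For $A$, the same construction gives a nonzero functional $\psi$ on $H^3\cap H^1_0$ which annihilates the range of $A-\la^2$ in this space. Here $\la^2$ is not an eigenvalue and $\al/\pi$ is irrational. Put $w(g)=\psi(\Delta^{-1}\rho^{-1/2}Lv)$, where $v$ is any smooth extension of $g$. This is well defined, and $w$ annihilates the boundary values of solutions. For a smooth $p\in H^1_0$ we have $\psi(p)=w(v|_{\p D})$ if $Lv=\rho^{1/2}\Delta p$. The last equation has the form (\ref{5}) with $\|f\|_{L_2}\le C\|\nabla p\|_{L_2}$, and we conclude as before.
\end{proof}

2. We construct solutions of $Lv=0$ by means of the transformation operator \cite[\S1.2]{Mar}
$$
(\cT f)(x)=f(x)+\int_{-x}^x\cK(x,\tau)f(\tau)\,d\tau .
$$
Its kernel solves the Goursat problem
$$
\cK_{xx}-\cK_{\tau\tau}=V(x)\cK,\qquad \cK(x,x)=\frac12\int_0^xV,\qquad \cK(x,-x)=0.
$$
Successive approximations in the variables $(x\pm\tau)/2$ show that $\cK$ is holomorphic in $(x,\tau,\ep)$ wherever the parallelogram with vertices $0$, $(x\pm\tau)/2$, $x$ avoids the pole $-1/\ep$. This includes the set $|\ep x|<1$, $|\ep\tau|<1$. For $\ep=0$ we have $\cK=0$. The operator $\cT$ preserves the Cauchy data at $x=0$, and $(\p_x^2-V)\cT=\cT\p_x^2$. Its inverse has the same form with the kernel $-\cK(\tau,x)$.

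We let $\cT$ act in the variable $x$ on functions in $D$. If $T_k$ are the Chebyshev polynomials, then the functions
$$
\Phi_0=\cT1,\qquad \Phi_{\pm k}=\tfrac12\,\cT\bigl(T_k(\ell_+)\pm T_k(\ell_-)\bigr),\quad k\ge1,
$$
satisfy $L\Phi_j=0$. In the case of $A$ put $g_j=\Phi_j|_{\p D}$ for all $j\in\Z$. In the case of $P$ put $g_j=N\Phi_j/(a|j|)$ for $j\neq0$, and
$$
g_0=1\quad(m=0),\qquad g_0=\frac{x\,(\rho^{m-1/2}-\rho^{-m-1/2})}{m\ep}\quad(m\ne0).
$$
Observe that $L\rho^{1/2\pm m}=0$ and $N\rho^{1/2\pm m}=\ep m(\la^{-1}\pm1)x\rho^{-1/2\pm m}$. Thus, in all cases, the distribution $w$ of Lemma \ref{l1} annihilates every $g_j$.

Let $e_0=1$, $e_k=\cos k\te$, $e_{-k}=\sin k\te$, and expand $g_j=\sum_nM_{jn}e_n$. The numbers $w_n=w(e_n)$ grow at most polynomially and satisfy
\begin{equation}\label{8}
\sum_{n\in\Z}M_{jn}(\al,\ep)\,w_n=0,\qquad j\in\Z.
\end{equation}
From now on $b$, $m$ and the sign of $\la$ are fixed, so that $\la$ is an analytic function of $\al$. We also fix a closed interval $I\subset(0,\pi/2)$ and numbers $0<\ep_0<\ep_1<1$. Put $d_0=1$ and
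$$
(d_k,d_{-k})=(\cos k\al,\ \sin k\al)\ \text{ for }A,\qquad
(d_k,d_{-k})=(-\sin k\al,\ \cos k\al)\ \text{ for }P.
$$
Write $\br j=\max(1,|j|)$ and $\delta(j,n)=\bigl||j|-|n|\bigr|$.

\begin{lem}\label{l2}
We have $M=\operatorname{diag}(d_j)+B$, where the entries of $B$ are holomorphic for $\al$ in a complex neighborhood of $I$ and $|\ep|<\ep_1$. For some $\gamma>0$,
\begin{equation}\label{9}
|B_{jn}(\al,\ep)|\le C\br j^{-1}e^{|j||\Im\al|}\,e^{-2\gamma\delta(j,n)}.
\end{equation}
For $\ep=0$ all entries of $B$ vanish, except possibly $B_{02}$.
\end{lem}

\begin{proof}
For $\ep=0$ we have $T_k(\ell_\pm)=\cos k(\te\mp\al)$ and $NT_k(\ell_\pm)=\pm ak\sin k(\te\mp\al)$ on $\p D$, while $g_0$ equals $1$ or $1-\cos2\te$. This proves the last assertion. The bound for $j=0$ is clear.

Let $k=|j|\ge1$. The integral parts of $\Phi_j$ have the form
\begin{equation}\label{10}
\int_{-x}^x\cK(x,\pm\tau)\,T_k(y\cos\al+\tau\sin\al)\,d\tau.
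\end{equation}
Their first derivatives are combinations of the functions $T_k(\ell_\pm)$ and of similar integrals with derivatives of $\cK$ as kernels, with coefficients independent of $k$. For $\p_y$ this follows by integration by parts. On $\p D$ make the substitution
$$
\tau=\frac{\cos(\te+\sigma)-\cos\al\cos\te}{\sin\al},\qquad -\al\le\sigma\le\al.
$$
It turns the Chebyshev polynomial in (\ref{10}) into $\cos k(\te+\sigma)$. For real values of the variables, $|\tau|\le|e^{i\sigma}-\cos\al|/\sin\al\le1$. Hence the kernels remain holomorphic and bounded for $|\Im\te|\le2\gamma$ and $\al$ near $I$, if $\gamma$ is small.

It follows that $g_j-d_je_j$ is a sum of a fixed number of terms
$$
k^{-1}G(\te,\sigma)\,e^{\pm ik(\te+\sigma)},
$$
taken at $\sigma=\al$ or $\sigma=-\al$ or integrated over $[-\al,\al]$. Here $G$ does not depend on $k$, and is periodic, holomorphic and bounded for $|\Im\te|\le2\gamma$. The factor $k^{-1}$ comes from the normalization of $g_j$ in the case of $P$, and from one integration by parts in $\sigma$ in the case of $A$. Estimating the Fourier coefficients of $G$, we obtain (\ref{9}).
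\end{proof}

3. We turn to the system (\ref{8}). Let $M_K$ be the matrix $(M_{jn})_{|j|,|n|\le K}$, and put
$$
\mu_K(\al,\ep)=\min_{\|\xi\|_\infty=1}\|M_K(\al,\ep)\xi\|_\infty,\qquad
S_K(\al)=\sum_{|j|\le K}\log\Bigl(1+\frac1{\br j|d_j(\al)|}\Bigr).
$$
For real $\al$ we have $S_K(\al)\ge\log(K+1)$. Below $K$ is always large. By (\ref{9}) and Cauchy's estimate,
\begin{equation}\label{11}
|\mu_K(\al,\ep)-\mu_K(\al',\ep)|\le CK|\al-\al'|
\end{equation}
if $\al$ and $\al'$ lie within distance $1/K$ of $I$.

\begin{lem}\label{l3}
Let $\beta(\ep)$ be holomorphic for $|\ep|<\ep_1$, with $\beta(0)=\al_0\in I$ and $|\beta-\al_0|\le K^{-2}$. Suppose that $S=S_K(\al_0)$ is finite. Then, for all $X>0$,
$$
\operatorname{mes}\{\ep\in(0,\ep_0):\ \mu_K(\beta(\ep),\ep)\le e^{-XS}\}\le Ce^{-cX},
$$
where $C,c$ do not depend on $K$, $\beta$ and $X$.
\end{lem}

\begin{proof}
Divide the $j$th row of $M_K(\beta(\ep),\ep)$ by $d_j(\al_0)$, and let $f(\ep)$ be the determinant of the resulting matrix. By Lemma \ref{l2}, $f(0)=1$. Since $|d_j(\beta)-d_j(\al_0)|\le C/\br j$, the $j$th row differs from that of the identity matrix by at most $C/(\br j|d_j(\al_0)|)$ in the $l_1$-norm. By Hadamard's inequality, $f$ and all the cofactors are bounded by $e^{CS}$. Also $|d_j(\al_0)|^{-1}\le Ke^S$ and $K\le e^S$. Cramer's rule therefore gives
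$$
|f(\ep)|\le e^{CS}\mu_K(\beta(\ep),\ep).
$$

The rest is a form of Cartan's estimate. By Jensen's formula, $f$ has at most $CS$ zeros $\zeta_i$ in the disc $|\ep|<(\ep_0+\ep_1)/2$. Dividing by their Blaschke product and using Harnack's inequality, we get
$$
-\log|f(\ep)|\le CS+\sum_i\log\frac2{|\ep-\zeta_i|},\qquad 0<\ep<\ep_0.
$$
By H\"older's inequality, $\int_0^{\ep_0}|f|^{-c/S}d\ep\le C$ for a small $c$. It remains to apply Chebyshev's inequality.
\end{proof}

In the next lemma it is essential that the exceptional set of $\ep$ does not depend on $\al$.

\begin{lem}\label{l4}
For almost every $\ep\in(0,\ep_0)$ the following holds. If $\al$ is an interior point of $I$ and $\al/\pi$ is irrational, then every polynomially bounded solution of $(\ref{8})$ decays exponentially.
\end{lem}

\begin{proof}
We remove two null sets of values of $\ep$, in steps c) and d). Their definitions do not involve $\al$ or the solution.

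By (\ref{9}) there is $\Lambda\ge1$ such that
\begin{equation}\label{12}
\sum_n|B_{jn}|e^{\gamma\delta(j,n)}\le\frac{\Lambda}{2\br j},\qquad
\sum_{k/2\le|j|\le2k}|B_{jn}|e^{\gamma\delta(j,n)}\le\frac\Lambda k.
\end{equation}
The first bound holds for $\al\in I$, and the second for $\al$ near $I$ with $2k|\Im\al|\le1$.

Let $w\ne0$ be a polynomially bounded solution. For $\kappa>0$ put $W_\kappa(j)=\sup_ne^{-\kappa\delta(j,n)}|w_n|<\infty$. Suppose that
\begin{equation}\label{13}
|w_j|\le\tfrac12W_\kappa(j)
\end{equation}
for all $j$ in a set $G$. By the triangle inequality, $e^{-\kappa\delta(i,j)}|w_j|\le\frac12W_\kappa(i)$ for $j\in G$ and any $i$. Hence
\begin{equation}\label{14}
W_\kappa(i)=\sup_{n\notin G}e^{-\kappa\delta(i,n)}|w_n|,\qquad i\in\Z.
\end{equation}
Call an index $j\neq0$ \emph{resonant} if $|d_j(\al)|<\Lambda/|j|$. By (\ref{8}) and (\ref{12}), inequality (\ref{13}) holds for nonresonant $j\ne0$ and all $\kappa\le\gamma$. In view of (\ref{14}), it suffices to prove (\ref{13}) with $\kappa=\gamma/2$ for all resonant $j$ with $|j|$ large.

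Put $\omega=2\al/\pi$, and denote the distance to $\Z$ by $\|\cdot\|$. Then $|d_j(\al)|\ge\frac12|\sin2j\al|\ge\|j\omega\|$. Let $s/q$ be a convergent of the continued fraction of $\omega$, with $q$ large, and let $q_+$ be the next denominator. Recall that
\begin{equation}\label{15}
|\omega-s/q|<\frac1{qq_+},\qquad \|l\omega\|>\frac1{2q}\quad(0<|l|<q).
\end{equation}
In particular, the numbers $\|k\omega\|$, $0\le k<q/2$, are more than $1/(2q)$ apart.

\smallskip
a) \emph{A barrier.} By the last remark, at most $8\Lambda$ integers in $[q/4,q/2)$ are moduli of resonant indices. Hence there is $K\in[q/4,q/2)$ such that no $j$ with $\delta(j,K)\le q/(100\Lambda)$ is resonant. By (\ref{14}), $W_\gamma(K)\le e^{-\gamma q/(200\Lambda)}$ for large $q$. For $\xi=(w_n)_{|n|\le K}$, relations (\ref{8}) and (\ref{12}) give $\|M_K\xi\|_\infty\le\Lambda W_\gamma(K)$, while $\|\xi\|_\infty$ stays bounded below as $q\to\infty$. Thus, for large $q$,
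\begin{equation}\label{16}
\mu_K(\al,\ep)\le e^{-2\eta q},\qquad \eta:=\gamma/(500\Lambda).
\end{equation}

\smallskip
b) \emph{A bound for $S_K$.} Let $Q$ be the least positive integer with $\|Q\omega\|\le2q^{-2/5}$. We claim that
\begin{equation}\label{17}
S_K(\al)\le C\bigl(\sqrt{q/Q}+q^{2/5}\log q\bigr).
\end{equation}
The indices with $\|j\omega\|>q^{-2/5}$, and $j=0$, contribute at most $Cq^{2/5}\log q$. Consider the remaining $k\in[1,K]$. Together with $0$, they are at least $Q$ apart. If $k$ is the $i$th smallest of them and $\|k\omega\|$ is the $i'$th smallest of the corresponding values, then $k\|k\omega\|\ge ii'Q/(2q)$. Therefore
$$
\log\Bigl(1+\frac1{k\|k\omega\|}\Bigr)\le
\log\Bigl(1+\frac{2q}{Qi^2}\Bigr)+\log\Bigl(1+\frac{2q}{Qi'^2}\Bigr).
$$
Since $\sum_{i\ge1}\log(1+X/i^2)\le\pi\sqrt X$, this proves (\ref{17}).

We note also that
\begin{equation}\label{18}
S_K(\al_0)\le2S_K(\al)\quad\text{if }\al_0\in\R,\ |\al-\al_0|\le1/(2q^2).
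\end{equation}
Indeed, in this case $|d_j(\al_0)-d_j(\al)|\le1/(4q)\le\frac12|d_j(\al)|$ for $|j|\le K$.

\smallskip
c) \emph{Very good rational approximations.} Consider all triples of integers $(q,s,K)$ such that $q/4\le K<q/2$, $\al_0=\pi s/(2q)\in I$ and $S_K(\al_0)<\infty$. Apply Lemma \ref{l3} with $\beta\equiv\al_0$. If $C_1$ is large, then the inequality
\begin{equation}\label{19}
\mu_K(\al_0,\ep)>q^{-C_1S_K(\al_0)}
\end{equation}
fails on a set of measure at most $Cq^{-4}$. There are at most $q^2$ triples with a given $q$. By the Borel--Cantelli lemma, we may assume that (\ref{19}) holds for all triples with large $q$.

Return to our convergent $s/q$ and the number $K$ from a). If $q_+\ge4q$, then (\ref{11}), (\ref{15}), (\ref{16}), (\ref{18}) and (\ref{19}) give
$$
q^{-2C_1S_K(\al)}\le e^{-2\eta q}+C/q_+.
$$
Since $S_K(\al)\le C\sqrt q$ by (\ref{17}), the first term on the right is negligible. So, whether or not $q_+\ge4q$,
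\begin{equation}\label{20}
\log q_+\le CS_K(\al)\log q.
\end{equation}
In particular, $\log q_+\le q^{3/5}$ for all large denominators.

This in turn improves (\ref{17}). We have $Q\to\infty$ as $q\to\infty$. Take consecutive denominators $q'\le Q<q'_+$. Then $1/(2q'_+)<\|Q\omega\|\le2q^{-2/5}$ and $\log q'_+\le Q^{3/5}$, whence $Q\ge c(\log q)^{5/3}$. Thus $S_K(\al)\le C\sqrt q\,(\log q)^{-5/6}$. Using (\ref{20}) again, we obtain, for large $q$,
\begin{equation}\label{21}
2S_K(\al)\le\sqrt q\,(\log q)^{-2/3},\qquad
100\Lambda q_+\le\exp\bigl(\sqrt q\,(\log q)^{1/3}\bigr).
\end{equation}

\smallskip
d) \emph{Double resonances.} Let $q$ be any large integer, let $q/4\le K<q/2$ and $j_0\in\Z$, and let $\al_0\in I$ be a zero of $d_{j_0}$. Put
$$
k=|j_0|,\qquad Z=\{j:\delta(j,j_0)<q\},\qquad
O=\{\al'\in\C:|\al'-\al_0|\le4\Lambda/k^2\}.
$$
Call $(q,K,j_0,\al_0)$ \emph{admissible} if
\begin{gather*}
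100\Lambda q\le k\le\exp\bigl(\sqrt q\,(\log q)^{1/3}\bigr),\qquad
S_K(\al_0)\le\sqrt q\,(\log q)^{-2/3},\\
|d_j(\al')|\ge2\Lambda/k\quad\text{for all }j\in Z\setminus\{j_0\},\ \al'\in O.
\end{gather*}
For an admissible quadruple, $\al'\in O$ and $|\ep|<\ep_1$, determine numbers $\chi_j$, $j\in Z$, from
$$
\chi_{j_0}=1,\qquad \chi_nd_n+\sum_{j\in Z}\chi_jB_{jn}=0\quad(n\in Z\setminus\{j_0\}).
$$
By (\ref{12}), this is a fixed point problem for a contraction with constant $1/2$ in the norm $\sup_je^{\gamma\delta(j,j_0)}|\chi_j|$. Its solution is holomorphic in $(\al',\ep)$, and $|\chi_j|\le e^{-\gamma\delta(j,j_0)}$. Hence
\begin{equation}\label{22}
\Bigl|\sum_{j\in Z}\chi_jB_{jn}\Bigr|\le\frac\Lambda k\,e^{-\gamma\delta(n,j_0)},\qquad n\in\Z.
\end{equation}
Put $\Sigma(\al',\ep)=d_{j_0}+\sum_{j\in Z}\chi_jB_{jj_0}$. On $O$ we have $|\Sigma-d_{j_0}|\le\Lambda/k$ and $|d_{j_0}|\ge\frac34k|\al'-\al_0|$. By Rouch\'e's theorem, $\Sigma$ has exactly one zero $\beta(\ep)$ in $O$, and $|\beta-\al_0|<2\Lambda/k^2\le K^{-2}$. This zero is holomorphic in $\ep$, and $\beta(0)=\al_0$. On $\p O$ we have $|\Sigma|/|\al'-\beta|\ge k/3\ge1$. By the minimum principle,
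\begin{equation}\label{23}
|\Sigma(\al',\ep)|\ge|\al'-\beta(\ep)|,\qquad \al'\in O.
\end{equation}
By Lemma \ref{l3}, the inequality
\begin{equation}\label{24}
\mu_K(\beta(\ep),\ep)>e^{-\eta q/2}
\end{equation}
fails on a set of measure at most $C\exp(-c\sqrt q\,(\log q)^{2/3})$. The number of admissible quadruples with a given $q$ is at most $Cq\exp(2\sqrt q\,(\log q)^{1/3})$. By the Borel--Cantelli lemma, we may assume that (\ref{24}) holds for all admissible quadruples with large $q$.

\smallskip
e) \emph{The bound at a resonant index.} Let $j_0$ be resonant, with $k=|j_0|$ large. Choose the denominator $q$ of $\omega$ for which $100\Lambda q\le k<100\Lambda q_+$, and take $K$ from a). Let $\al_0$ be the zero of $d_{j_0}$ nearest to $\al$. Then $|\al-\al_0|\le2\Lambda/k^2$.

For $j\in Z$ with $|j|\ne k$, we have by (\ref{15})
$$
|d_j(\al)|\ge\|j\omega\|\ge\frac1{2q}-\frac\Lambda k\ge\frac{49\Lambda}k.
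$$
Also $|d_{-j_0}(\al)|\ge1/2\ge49\Lambda/k$, because $d_k^2+d_{-k}^2=1$. For $j\in Z$ and $\al'\in O$ we have $|d_j(\al')-d_j(\al)|\le24\Lambda/k$. Together with (\ref{18}) and (\ref{21}), this shows that $(q,K,j_0,\al_0)$ is admissible.

Comparing (\ref{16}) with (\ref{24}) and using (\ref{11}), we get $|\al-\beta(\ep)|\ge e^{-\eta q}$. Multiply the equations (\ref{8}) with $j\in Z$ by $\chi_j$ and add them:
$$
\Sigma(\al,\ep)\,w_{j_0}=-\sum_{n\notin Z}\Bigl(\sum_{j\in Z}\chi_jB_{jn}\Bigr)w_n.
$$
By (\ref{22}) and (\ref{23}),
$$
|w_{j_0}|\le Ce^{(\eta-\gamma/2)q}\,W_{\gamma/2}(j_0)\le\tfrac12W_{\gamma/2}(j_0),
$$
since $q\to\infty$ as $k\to\infty$. This is (\ref{13}), and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Apply Lemma \ref{l4} to both operators, all $m$, both signs of $\la$, a sequence of intervals $I$ exhausting $(0,\pi/2)$, and a sequence $\ep_0\to1$. Let $\ep=1/R$ lie outside the resulting countable union of null sets. Suppose that the spectrum in some sector is not pure point. The Fourier coefficients of the distribution $w$ from Lemma \ref{l1} satisfy (\ref{8}), so they decay exponentially. Then $w$ is smooth, a contradiction.
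\end{proof}

\section{Singular continuous spectrum for a generic torus}\label{s2}

1. Denote by $H_0$ the space of axisymmetric fields in $H$, and by $H_0'$ the orthogonal complement in $H_0$ of the steady flows $H_0\cap\ker P$. Let $A_1$ be the restriction of $A$ to the sector $m=1$.

\begin{teo}\label{t2}
There is a residual set $\mathcal R\subset(1,\infty)$ such that, for all $R\in\mathcal R$ and all $b>0$, the operators $P|_{H_0'}$ and $A_1$ in $\Omega_{R,b}$ have purely singular continuous spectrum.
\end{teo}

We first reduce both operators to a single family on a fixed space. Throughout this section $V=3/(4r^2)$, where $r=R+x$. Equip $H^1_0(D)$ with the Dirichlet inner product. Let $A_D$ and $\mathcal V(R)$ be the operators on it with the quadratic forms $\iint|v_y|^2$ and $\iint V|v|^2$. Put
$$
\cA(R)=(1+\mathcal V(R))^{-1/2}A_D\,(1+\mathcal V(R))^{-1/2}.
$$
This family is holomorphic near $(1,\infty)$ and selfadjoint for real $R$, and $\cA(R)-A_D$ is compact.

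After the substitution $p=r^{-1/2}v$, the quadratic form of $A_1$ and the square of the norm become, up to a common factor,
\begin{equation}\label{25}
\iint_D b^{-2}|v_y|^2\quad\text{and}\quad\iint_D\bigl(|v_x|^2+V|v|^2+b^{-2}|v_y|^2\bigr).
\end{equation}
Hence $A_1$ is unitarily equivalent to $\cA\,(b^2(1-\cA)+\cA)^{-1}$ and has the same spectral type as $\cA$.

The space $H_0$ is the sum of the meridional and the azimuthal fields, and $P$ maps each summand into the other. A meridional field has the form $(u_r,u_z)=r^{-1}(-\psi_z,\psi_r)$, where $\psi=r^{1/2}v$ and $v\in H_0^1(D)$. For such a field $Pu=iu_re_\varphi$, and $\|Pu\|^2$ and $\|u\|^2$ are again given by (\ref{25}). By the polar decomposition, $P|_{H'_0}$ is unitarily equivalent to $A_1^{1/2}\oplus(-A_1^{1/2})$. So it suffices to study $\cA(R)$.

The equation $\cA(R)u=\nu u$ means that $v=(1+\mathcal V)^{-1/2}u$ satisfies
\begin{equation}\label{26}
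v_{xx}-a^2v_{yy}-Vv=0,\quad v\in H^1_0(D),\qquad \nu=\cos^2\al,\quad a=\tan\al.
\end{equation}
If $R$ is real and $u\ne0$, then $0<\nu<1$ and
\begin{equation}\label{27}
(\cA'(R)u,u)=-\nu\iint_D\p_RV\,|v|^2>0.
\end{equation}

\begin{lem}\label{l5}
Suppose that the set of $R>1$ for which $\cA(R)$ has an eigenvalue is not meagre. Then, in some complex disc centered on $(1,\infty)$, there are holomorphic functions $\nu(R)$ and $u(R)\ne0$ such that $\cA(R)u(R)=\nu(R)u(R)$.
\end{lem}

\begin{proof}
The nonreal spectrum of $\cA(R)$ consists of isolated eigenvalues of finite multiplicity. Fix a real $R_0$ for which $\cA_0=\cA(R_0)$ has an eigenvalue. For small $s>0$ write $\cA(R_0+is)=\cA_0+is\mathcal B_s$. As $s\to0$, the operators $\mathcal B_s$ converge in norm to the compact selfadjoint operator $\mathcal B=\cA'(R_0)$.

Let $E_\nu$ be the orthogonal projection onto $\ker(\cA_0-\nu)$. We call the positive eigenvalues $\zeta_0$ of the operators $E_{\nu_0}\mathcal BE_{\nu_0}$, $\nu_0\in\R$, \emph{velocities}. By (\ref{27}) there is at least one. Since $\mathcal B$ is compact, only finitely many pairs $(\nu_0,\zeta_0)$ have $\zeta_0$ above a given positive number. Choose rational numbers $0<c_1<c_2$ such that $[c_1,c_2]$ contains no velocity and some velocity exceeds $c_2$.

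For $\nu=\nu_0+is\zeta$ with $\nu_0\in\R$ and $\Re\zeta>0$, put $G=is(\nu-\cA_0)^{-1}$. Then $\|G\|\le1/\Re\zeta$. The point $\nu$ belongs to the spectrum of $\cA(R_0+is)$ if and only if $1-G\mathcal B_s$ is not invertible. Let $s\to0$ and $\zeta\to\zeta_0\in\C\cup\{\infty\}$, with $\Re\zeta\ge c_1$. By the spectral theorem, $G\to E_{\nu_0}/\zeta_0$ strongly, and the adjoints also converge strongly. Since $\mathcal B$ is compact,
\begin{equation}\label{28}
G\mathcal B_s\to E_{\nu_0}\mathcal B/\zeta_0,\qquad
G\mathcal B_sG\to E_{\nu_0}\mathcal BE_{\nu_0}/\zeta_0^2
\end{equation}
in norm. The operator $1-E_{\nu_0}\mathcal B/\zeta_0$ is invertible unless $\zeta_0$ is a velocity belonging to $\nu_0$.

Now take any eigenvalues $\nu$ of $\cA(R_0+is)$ with $\Im\nu\ge c_1s$ and $s\to0$. A subsequence of them converges to a real $\nu_0$, and by the above every limit point of $(\nu-\nu_0)/(is)$ is a velocity belonging to $\nu_0$. Hence, for a fixed small $\varrho$ and all small $s$, these eigenvalues lie in the finitely many disjoint discs
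$$
\{\nu_0+is\zeta:\ |\zeta-\zeta_0|<\varrho\}\subset\{\Im\nu>c_2s\}
$$
which correspond to the velocities $\zeta_0>c_2$. On the boundary of such a disc,
$$
is(\nu-\cA(R_0+is))^{-1}=G+(1-G\mathcal B_s)^{-1}G\mathcal B_sG.
$$
The first term is holomorphic inside the disc. By (\ref{28}), the second converges uniformly in norm to $((\zeta-E_{\nu_0}\mathcal BE_{\nu_0})^{-1}-\zeta^{-1})E_{\nu_0}$. Thus the Riesz projection of the disc converges to the eigenprojection of $E_{\nu_0}\mathcal BE_{\nu_0}$ at $\zeta_0$.

Let $\mathcal P(R_0+is)$ be the Riesz projection for the spectrum in $\Im\nu\ge c_2s$. We have shown that it converges to a nonzero orthogonal projection. In particular, for some rational $s_0>0$,
\begin{equation}\label{29}
\begin{gathered}
\cA(R_0+is)\text{ has no spectrum in }c_1s<\Im\nu<c_2s,\\
1\le\|\mathcal P(R_0+is)\|\le2\qquad(0<s\le s_0).
\end{gathered}
\end{equation}
For fixed $c_1,c_2,s_0$, condition (\ref{29}) defines a closed set of points $R_0$ in each compact interval, because isolated eigenvalues and Riesz projections depend continuously on the operator. By assumption, one of these countably many closed sets contains an open interval $I_0$.

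The function $\mathcal P$ is bounded and holomorphic in $I_0+i(0,s_0)$. It has a selfadjoint vertical limit at every $R_0\in I_0$. Indeed, by the argument above, (\ref{29}) implies that there is a velocity at $R_0$ not less than $c_2$ and none in $(c_1,c_2)$, so the same argument applies with a smaller interval in place of $[c_1,c_2]$. By Morera's theorem, the formula $\mathcal P(\overline R)=\mathcal P(R)^*$ continues $\mathcal P$ holomorphically across $I_0$. We obtain a holomorphic family of nonzero projections of finite rank commuting with $\cA(R)$. Finite-dimensional perturbation theory \cite[Chapters II and VII]{Kat} now gives the required eigenpair.
\end{proof}

2. We show that no such holomorphic eigenpair exists. Assume the contrary. By (\ref{27}), $\nu'(R)>0$ for real $R$, so we can take $\al$ as the parameter. We obtain solutions $v=v(\al)\ne0$ of (\ref{26}) with $R=R(\al)$, holomorphic in a small disc $\mathcal O$ centered on $(0,\pi/2)$. For real $\al$ the number $R(\al)$ is real.

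Denote by $\mathcal E_h$ the open ellipse $\{\cos\te:|\Im\te|<h\}$, and put $h(\al)=\Re\operatorname{arccosh}R(\al)$. This function is harmonic, and the pole $-R$ of $V$ lies on $\p\mathcal E_{h(\al)}$. We use the notation of Section \ref{s1} for the operator $A$ and $m=1$.

\begin{lem}\label{l6}
For real $\al\in\mathcal O$ we have $v=\cT v^0$, where $v^0=F_+(\ell_+)+F_-(\ell_-)$ and the functions $F_\pm$ are holomorphic in a neighborhood of the closure of $\mathcal E_{h(\al)}$.
\end{lem}

\begin{proof}
The function $v^0=\cT^{-1}v$ is holomorphic in $\al\in\mathcal O$ with values in $H^1(D)$.

First let $\al$ be nonreal. Then $a^2$ is nonreal, and a constant multiple of equation (\ref{26}) is strongly elliptic. Solutions of the Dirichlet problem for such an equation with analytic coefficients and analytic boundary are analytic up to the boundary \cite{MN}. So $v$ and $v^0$ are analytic on $\overline D$, and $v^0_{xx}=a^2v^0_{yy}$. Each of $\ell_\pm$ maps $D$ bijectively onto $\mathcal E_{|\Im\al|}$. Hence $v^0=F_+(\ell_+)+F_-(\ell_-)$, with $F_\pm$ holomorphic near the closure of this ellipse.

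Expand $F_\pm=\sum_kf_k^\pm T_k$. Then $v=\sum_jc_j\Phi_j$, where $c_{\pm k}=f^+_k\pm f^-_k$ for $k\geq1$. The numbers $\tilde c_j=c_je^{|j||\Im\al|}$ are $O(e^{-\kappa|j|})$ for some $\kappa>0$, and the boundary condition reads $\sum_jc_jM_{jn}=0$.

Let $h''<h'<h(\al)$; we may assume that $\kappa<h''$. In (\ref{10}) put $x=\sin\te$, $y=\cos\te$ with $|\Im\te|\le h'$, and integrate along the straight segment. The kernel is holomorphic there, since $[0,x]$ avoids $-R$. The argument of $T_k$ runs over the segment between $\cos(\te+\al)$ and $\cos(\te-\al)$. By convexity, it stays in the closure of $\mathcal E_{|\Im\te|+|\Im\al|}$. One integration by parts therefore bounds (\ref{10}) by $Ck^{-1}e^{k(|\Im\te|+|\Im\al|)}$. Computing the Fourier coefficients on the lines $\Im\te=0$ and $|\Im\te|=h'$, we get
$$
|B_{jn}|\le C\br j^{-1}e^{|j||\Im\al|}\min\bigl(1,e^{-h'(|n|-|j|)}\bigr).
$$
Since $|d_n|\ge c\,e^{|n||\Im\al|}$, with constants depending on $\al$, it follows that
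$$
|\tilde c_n|\le C\sum_j\br j^{-1}\min\bigl(1,e^{-h'(|n|-|j|)}\bigr)|\tilde c_j|.
$$
For $X>1$ consider the weight $\varpi_n=\min(e^{h''|n|},Xe^{\kappa|n|})$. With $\kappa'=\min(\kappa,h'-h'')$ we obtain
$$
\varpi_n|\tilde c_n|\le C\sum_j\br j^{-1}e^{-\kappa'\delta(j,n)}\cdot\sup_l\varpi_l|\tilde c_l|.
$$
The supremum is finite, and the factor in front of it is below $1/2$ for $|n|\ge n_0$, where $n_0$ does not depend on $X$. So the supremum is attained for $|n|<n_0$. Letting $X\to\infty$ and then $h''\to h(\al)$, we find that
\begin{equation}\label{30}
\limsup_{k\to\infty}k^{-1}\log|f_k^\pm(\al)|\le-h(\al)-|\Im\al|,\qquad\al\in\mathcal O\setminus\R.
\end{equation}

Next, $\iint_DT_k'(\ell_\pm)T_n'(\ell_\pm)\,dx\,dy$ equals $\pi k^2$ for $n=k$ and $0$ otherwise. This holds for real $\al$, and hence for all $\al$. Consequently,
\begin{equation}\label{31}
f_k^\pm(\al)=\frac1{2\pi k^2}\iint_D\Bigl(\frac{v^0_y}{\cos\al}\pm\frac{v^0_x}{\sin\al}\Bigr)T_k'(\ell_\pm)\,dx\,dy,\qquad k\ge1.
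\end{equation}
By continuity, $v^0_{xx}=a^2v^0_{yy}$ for real $\al$ as well. In this case $v^0=F_+(\ell_+)+F_-(\ell_-)$ with $F'_\pm(\ell_\pm)\in L_2(D)$, and (\ref{31}) gives the coefficients of the orthogonal expansions $F'_\pm=\sum f_k^\pm T_k'$.

By (\ref{31}), the functions $f^\pm_k$ are holomorphic in the whole disc $\mathcal O$. The functions $k^{-1}\log|f_k^\pm|$ are therefore subharmonic, and they are locally bounded above uniformly in $k$. Apply the mean value inequality on a circle of small radius $\varrho$ about a real point $\al$. By (\ref{30}), Fatou's lemma and the harmonicity of $h$,
$$
\limsup_{k\to\infty}k^{-1}\log|f_k^\pm(\al)|\le-h(\al)-2\varrho/\pi.
$$
So the Chebyshev series converge in an ellipse strictly larger than $\mathcal E_{h(\al)}$.
\end{proof}

This extra width allows us to continue $v$ up to a complex point where the circle $x^2+y^2=1$ meets the axis $r=0$.

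\begin{lem}\label{l7}
The set of $R>1$ for which $\cA(R)$ has an eigenvalue is meagre.
\end{lem}

\begin{proof}
Otherwise Lemmas \ref{l5} and \ref{l6} apply. From now on $\al\in\mathcal O$ is real. Put $Y=\sqrt{R^2-1}$, so that $R$ and $Y$ are the semiaxes of $\mathcal E_{h(\al)}$.

\smallskip
a) \emph{The quantity $aY/R$ is not constant.} By (\ref{26}), $a^2\|v_y\|^2\ge\|v_x\|^2$, the norms being those of $L_2(D)$. Differentiating (\ref{26}) with respect to $R$ and pairing with $v$, we get $(a^2)'\|v_y\|^2=-\frac32\iint r^{-3}|v|^2$. Moreover, $|v(x,y)|^2\le\frac12(1-x^2)\int|v_x|^2dx$. Hence
$$
|(\log a^2)'|\le\frac34\int_{-1}^1\frac{1-x^2}{(R+x)^3}\,dx
=\frac34\Bigl(\frac{2R}{R^2-1}-\log\frac{R+1}{R-1}\Bigr)
<\frac{2R}{R^2-1}-\frac2R.
$$
The right-hand side equals $(\log(Y^2/R^2))'$. So $aY/R$ is strictly increasing in $R$.

\smallskip
b) \emph{The choice of $\al$.} Consider the equation
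\begin{equation}\label{32}
\psi_{rr}-r^{-1}\psi_r-\psi_{\xi\xi}=0.
\end{equation}
A homogeneous polynomial $\sum_lb_lr^l\xi^{n-l}$ solves it if and only if $b_1=0$ and $l(l-2)b_l=(n-l+2)(n-l+1)b_{l-2}$ for $2\le l\le n$. For $n\ge2$ this forces $b_0=0$, and $b_2$ determines the polynomial. For $n=0,1$ the solutions are multiples of $1$ and $\xi$. Thus only countably many complex lines through the origin lie in the zero set of a nonzero homogeneous polynomial solution.

By a), we can fix $\al$ so that the line $\xi=-iRr/(aY)$ is not one of them. Put $\xi=(y-iY)/a$. This line is the tangent at the point $r=\xi=0$ to the curve
\begin{equation}\label{33}
y=i\sqrt{(R-r)^2-1}.
\end{equation}
It follows that a solution of (\ref{32}) which is holomorphic near this point and vanishes on (\ref{33}) is identically zero. Indeed, otherwise the lowest term of its Taylor series would be a nonzero homogeneous solution vanishing on the tangent.

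\smallskip
c) \emph{Continuation to the axis.} If $y\in[0,iY]$ and $\tau\in[-R,R]$, then the points $y\cos\al\pm\tau\sin\al$ lie in the closure of $\mathcal E_{h(\al)}$. By Lemma \ref{l6}, the formula $v=\cT v^0$, with integration along straight segments, defines a holomorphic function near $(-R,R)\times[0,iY]$. The same formula shows that $v(\sin\te,\cos\te)$ is holomorphic for $|\Im\te|<h(\al)$. This function vanishes for real $\te$, and hence identically. Taking $\Re\te=-\pi/2$, we see that $\psi=r^{1/2}v$ vanishes on the curve (\ref{33}) for $0<r\le R-1$. By (\ref{26}), $\psi$ satisfies (\ref{32}).

We claim that, for small $r>0$ and $y$ near $iY$,
\begin{equation}\label{34}
\psi=\psi^0+\psi^1\log r,
\end{equation}
where $\psi^0$ and $\psi^1$ are holomorphic near $r=0$, $y=iY$.

To see this, first apply $\cT$ to $f(\tau)=e^{\kappa\tau}$, $\kappa\in\C$. The function $\phi(r)=r^{1/2}(\cT f)(r-R)$ solves $\phi''-\phi'/r=\kappa^2\phi$, and its Cauchy data at $r=R$ are polynomial in $\kappa$. In terms of the modified Bessel functions $I_1,K_1$, this equation has the solutions
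$$
\phi_1=rI_1(\kappa r)/\kappa,\qquad \phi_2=E(\kappa r)+\kappa^2\phi_1\log r,
$$
where $E(\zeta)=\zeta K_1(\zeta)-\zeta I_1(\zeta)\log\zeta$ is an even entire function. They satisfy $\phi_2\phi_1'-\phi_1\phi_2'=r$. The functions $I_1$, $E$ and their derivatives are $O((1+|\zeta|)^2e^{|\Re\zeta|})$. Hence $\phi=\phi^0+\phi^1\log r$, where the $\phi^l$ are entire in $(r,\kappa)$ and, for every small $\varrho>0$,
$$
|\phi^l(r,\kappa)|\le C_\varrho\,e^{R|\Re\kappa|+2\varrho|\kappa|},\qquad r\in\C,\ |r|\le\varrho.
$$
By P\'olya's theorem \cite[Chapter 5]{Boa}, the Borel transforms $\hat\phi^l(r,\tau)$ with respect to $\kappa$ are holomorphic for $|r|<\varrho$ and $\operatorname{dist}(\tau,[-R,R])>2\varrho$, and
$$
r^{1/2}(\cT f)(r-R)=\frac1{2\pi i}\oint\bigl(\hat\phi^0(r,\tau)+\hat\phi^1(r,\tau)\log r\bigr)f(\tau)\,d\tau,\qquad 0<r<\varrho.
$$
Here the contour surrounds $[-R,R]$ at distance $3\varrho$. By the density of linear combinations of exponentials, this identity holds for every $f$ holomorphic on and inside the contour. Taking $\varrho$ small and $f(\tau)=v^0(\tau,y)$, we obtain (\ref{34}).

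Since $\log r$ is not meromorphic at $0$, both $\psi^0$ and $\psi^1$ vanish on the curve (\ref{33}), and $\psi^1$ solves (\ref{32}). By b), $\psi^1=0$. Then $\psi^0$ solves (\ref{32}), and b) gives $\psi^0=0$. By analytic continuation along $(-R,R)\times[0,iY]$, the function $v$ vanishes near the origin. Since $v$ is analytic in $D$ by Lemma \ref{l6}, it vanishes in $D$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
The bounded selfadjoint operators on a separable Hilbert space which have no absolutely continuous spectrum form a $G_\delta$ set in the norm topology \cite[Theorem 1.2]{Sim}. Hence the set of $R$ for which $\cA(R)$ has no absolutely continuous spectrum is a $G_\delta$. It is dense by Theorem \ref{t1} applied to $A_1$. Removing from it the meagre set of Lemma \ref{l7}, we obtain $\mathcal R$.
\end{proof}

\section{Behavior of the solutions and of the energy as $t\to\infty$}\label{s3}

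The energy $\|u(t)\|_{L_2}^2$ of a solution of (\ref{1}) is conserved. The preceding theorems determine whether or not it passes to arbitrarily small scales.

\begin{teo}\label{t3}
Let $b>0$.

{\rm a)} For almost every $R>1$, every solution of $(\ref{1})$ in $\Omega_{R,b}$ with $u_0\in H$ is an almost periodic function of $t$ with values in $L_2$.

{\rm b)} Let $R\in\mathcal R$ and $u_0\in H_0$, and let $\overline u$ be the orthogonal projection of $u_0$ onto the steady flows. Then the norm $\|u(t)-\overline u\|_{L_2}$ is constant, whereas
$$
\lim_{T\to\infty}\frac1T\int_0^T\|\mathcal C(u(t)-\overline u)\|^2\,dt=0
$$
for every compact operator $\mathcal C$ on $H$. In particular, no nonsteady axisymmetric solution is almost periodic.
\end{teo}

\begin{proof}
In case a), Theorem \ref{t1} gives an orthogonal expansion $u(t)=\sum_ne^{i\la_nt}u^{(n)}$, which converges uniformly in $t$.

In case b), the spectral measure of $u_0-\overline u\in H_0'$ is continuous by Theorem \ref{t2}. For $\mathcal C$ of rank one, the limit relation is Wiener's theorem on Fourier transforms of continuous measures. The general case follows by approximation. If $u(t)$ were almost periodic, its range would be precompact. Some projection $\mathcal C$ of finite rank would then retain at least half the norm of $u(t)-\overline u$ for all $t$, which forces $u_0=\overline u$.
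\end{proof}

The same reasoning applies to problem (\ref{2}). For almost every $R$, the functions $p_z$ and $\nabla p_t$, which make up the energy, are almost periodic for all initial data in $H^1_0$. For $R\in\mathcal R$, they are not both almost periodic for any nonzero solution in the sector $m=1$.

\medskip
We end with the limits of these results. The proofs do not tell which alternative holds for a given number $R$, such as $R=2$. Theorem \ref{t2} relies on the monotonicity (\ref{27}), and we do not know whether a generic torus has nonaxisymmetric modes of nonzero frequency. Finally, a torus is not convex, and we leave open whether ellipsoids are the only smooth convex containers with a complete system of inertial modes.

\end{document}
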